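\documentclass[reqno,12pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Def}{Def}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\hcA{\hat{\mathcal{A}}}
\def\hcF{\hat{\mathcal{F}}}
\def\eps{\epsilon}
\def\tw{\tilde{w}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Deformations of Poisson pencils across the caustic]{Deformations of Poisson pencils across the caustic of a Frobenius manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the deformation complex of a Poisson pencil of hydrodynamic type localizes at the eigenvalues of the pencil. We use this to classify the holomorphic dispersive deformations of the pencil of a generically semisimple Frobenius manifold, non-semisimple points included, provided that triple eigenvalues occur only in codimension at least two. The central invariants determine the deformation, and the only obstruction to its existence is a crystallographic condition along the caustic.
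\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the approach of Dubrovin and Zhang to integrable hierarchies the initial datum is a Frobenius manifold $M$. Its formal loop space carries a pencil of Poisson brackets of hydrodynamic type, and one looks for the dispersive deformations of this pencil up to Miura transformations. For the Frobenius manifolds of Gromov-Witten theory and of singularity theory the dispersive terms account for the higher genera, see~\cite{dz01}.

Near a point where the eigenvalues of the pencil are distinct, the problem is solved. Each eigenvalue carries a function of one variable, its central invariant. These functions determine the deformation~\cite{lz05,dlz06}, and they can be prescribed at will~\cite{cps15}. The second statement rests on a vanishing theorem for the bihamiltonian cohomology, first obtained for the KdV pencil by Liu and Zhang~\cite{lz13} and extended to all degrees by Carlet, Posthuma and Shadrin~\cite{cps14}; see also~\cite{b08,cks16}.

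Many Frobenius manifolds, such as unfoldings of singularities and orbit spaces of Coxeter groups, are centered at a point where the multiplication is not semisimple. A deformation constructed on the semisimple locus may become singular along the caustic, and the theorems above do not say which deformations live on the whole of $M$. The results we know of concern particular deformations. The Drinfeld-Sokolov pencils are polynomial, and their central invariants were computed in~\cite{dlz08}. For the topological deformation, the behaviour near the caustic of the genus one potential, of the ancestor potential and of the cohomological field theory was studied in~\cite{h02,s03}, \cite{m14} and~\cite{j18}, respectively. For pencils that are nowhere semisimple there are low order computations and families of examples~\cite{dvls16,cms26}.

Here we solve the problem for all generically semisimple Frobenius manifolds on which three eigenvalues collide only in codimension at least two. At a generic collision two eigenvalues have the form $w\pm\tau^{m/2}$ for an integer $m\geq2$. Let $c_+$ and $c_-$ be their central invariants. We prove (Theorem~\ref{mainthm}) that a holomorphic deformation on $M$ with prescribed central invariants exists if and only if at every such collision
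\begin{equation}\label{adm}
\begin{cases}
c_+,\ c_- \text{ are arbitrary} & m=2,\\
c_+=c_- & m=3,\\
c_+=2c_- \ \text{ or } \ c_-=2c_+ & m=4,\\
c_+=3c_- \ \text{ or } \ c_-=3c_+ & m=6,\\
c_+=c_-=0 & \text{else,}
\end{cases}
\end{equation}
and that it is unique up to a holomorphic Miura transformation. Neither the deeper strata of the caustic nor the topology of $M$ give further obstructions or moduli. Deformations are taken to start at order $\eps^2$.

For instance, the deformations at the origin of the unfolding of any isolated hypersurface singularity are parametrized by one function of one variable, whatever the Milnor number. On the orbit space of a Weyl group the central invariants must be those of a Drinfeld-Sokolov pencil, up to a common function. The pencil of an irreducible non-crystallographic Coxeter group has no non-trivial deformation.

The proof is based on a principle that holds for all pencils $P_2-\lambda P_1$, with no semisimplicity assumption: to deform the pencil at a point is the same as to deform, independently, the germs of the family $P_2-\lambda P_1$ at the values of $\lambda$ where it degenerates (Proposition~\ref{mainprop}). At a simple eigenvalue one finds the Virasoro bracket, and the central invariant is its central charge. At a double eigenvalue one finds the classical $W$-algebras of rank two, which explains~\eqref{adm}.

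\subsection{Outline of the paper}

Section~\ref{secdef} fixes the notation and states the problem. Section~\ref{secmc} collects standard facts on Maurer-Cartan elements. In Section~\ref{secloc} we prove the localization principle and construct deformations at generic points of the caustic. In Section~\ref{secnf} we find a canonical representative of each Miura class. In Section~\ref{seccryst} we show that~\eqref{adm} is necessary, and in Section~\ref{secmain} we derive the classification and its consequences.

\section{Polyvector fields and Poisson pencils}\label{secdef}

In this Section we set up the deformation problem in the holomorphic category. The formalism is explained in detail in~\cite{dz01,lz13}.

\subsection{Basic definitions}

Let $M$ be a connected complex manifold of dimension $n$. We denote by $\hcA$ the sheaf of supercommutative algebras given in local coordinates $u^i=u^{i,0}$ by
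\begin{equation}
\hcA=\cO_M[u^{i,s+1},\theta_i^s \ ;\ 1\leq i\leq n,\ s\geq0],
\end{equation}
with odd $\theta_i^s$. The variables $u^{i,s}$, $\theta_i^s$ have standard degree $s$, and the super degree counts the $\theta$'s. The component of super degree $p$ and standard degree $d$ is $\hcA^p_d$. The derivation $\partial$ raises the index $s$ by one, and $\hcF=\hcA/\partial\hcA$ is the sheaf of local polyvector fields, with projection $\int$ and Schouten bracket $[\cdot,\cdot]$.

A Poisson structure is an element $P\in\hcF^2$ with $[P,P]=0$. The differential $[P,\cdot]$ lifts to the differential
\begin{equation}
D_P=\sum_{i,s}\Big(\partial^s(\delta_{\theta_i}P)\frac{\partial}{\partial u^{i,s}}+\partial^s(\delta_{u^i}P)\frac{\partial}{\partial\theta_i^s}\Big)
\end{equation}
on $\hcA$, where $\delta$ denotes the variational derivatives. It commutes with $\partial$.

The elements of $\hcF^1_d$ are evolutionary vector fields, and those of $\hcF^2_d$ are skew-adjoint matrix differential operators. In a chart both are given by finitely many uniquely determined holomorphic functions. Hence the identity theorem applies to them, and so does the Hartogs theorem on extension over analytic subsets of codimension two.

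\subsection{Deformations of a pencil}

A Poisson structure of hydrodynamic type, $P\in\hcF^2_1$, has the form $g^{ij}\partial+\sum_l\Gamma^{ij}_lu^{l,1}$. Where $g$ is non-degenerate it is a flat metric, and $P$ is constant in its flat coordinates. A \emph{pencil} is a pair of such structures with $[P_1,P_2]=0$ and $g_1$ non-degenerate. We write $P_\lambda=P_2-\lambda P_1$, and call the roots of $\det(g_2-\lambda g_1)$ the \emph{eigenvalues}.

A \emph{deformation} is a pair of compatible Poisson structures
\begin{equation}
P_i^\eps=P_i+\sum_{k\geq2}\eps^kP_i^{[k]},\qquad P_i^{[k]}\in\hcF^2_{k+1},\quad i=1,2.
\end{equation}
Two deformations are \emph{equivalent} if they are related by a Miura transformation $\exp(\ad X)$, where $X=\sum_{k\geq2}\eps^kX_k$ and $X_k\in\hcF^1_k$. We do not allow a term linear in $\eps$; in the semisimple theory such a term can always be removed locally~\cite{lz05,dlz06}. We speak of deformations \emph{on $M$} or \emph{at a point $o$}, according to whether all coefficients are global sections or germs.

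\begin{remark}\label{trunc}
The statements of Sections~\ref{secmc}--\ref{secnf} hold, with the same proofs, for deformations modulo $\eps^N$, $N\geq3$. A deformation at $o$ is defined modulo $\eps^N$ on a neighbourhood of $o$. Whenever we pass from a point to nearby points, we do so for each $N$ separately.
\end{remark}

If we set $u^{i,s}=0$ for $s\geq1$ in the operator $P^\eps_\lambda=P_2^\eps-\lambda P_1^\eps$, we obtain a matrix $S(\eps\partial)\partial$, with $S(\kappa)=g_2-\lambda g_1+O(\kappa^2)$. We put
\begin{equation}
\Delta=\det S(\kappa).
\end{equation}
A change of variables acts on a bivector by $P\mapsto APA^\dagger$, where $A$ is its linearization, and Miura transformations fix the constant loops. Therefore changes of coordinates and Miura transformations multiply $\Delta$ by an invertible series in $\kappa$. This is also true if they depend on $\lambda$.

\subsection{The pencil of a Frobenius manifold}\label{secfrob}

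Let $M$ be a Frobenius manifold with metric $\eta$, product $\circ$, unit $e$ and Euler field $E$. We also allow products of Frobenius manifolds of different charges. The metrics $g_1=\eta^{-1}$ and $g_2(\omega,\omega')=\iota_E(\omega\circ\omega')$ define a pencil, whose eigenvalues are those of $E\circ$. We use the following facts from~\cite{d96,dz01}.

The translation of $g_2$ by $\lambda e$ is $g_2-\lambda g_1$, and its inverse is the covariant metric
\begin{equation}\label{cov}
G_\lambda=\eta\big((E-\lambda e)^{-1}\circ\,\cdot\,,\,\cdot\,\big).
\end{equation}
Let $t^a$ be flat coordinates of $\eta$ with $e=\partial/\partial t^1$. The structure constants $C^b_{ac}$ do not depend on $t^1$. The vector fields $Y_1,\dots,Y_n,Y_0\in\hcF^1_1$ with components
\begin{equation}\label{flows}
Y_a^b=\sum_cC^b_{ac}t^{c,1},\qquad Y_0^b=\sum_{a=1}^nt^aY_a^b
\end{equation}
belong to the principal hierarchy, so they preserve $P_1$ and $P_2$.

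We always assume that $M$ is generically semisimple. Then the set $M^\circ$ where the eigenvalues are distinct is open and dense. We call a point \emph{ordinary} if all eigenvalues have multiplicity at most two there. We call $M$ \emph{ordinary} if the remaining points form a set of codimension at least two.

By~\cite[Theorems 2.11 and 4.7]{h02}, the germ of $(M,\circ,e,E)$ at an ordinary point $o$ is a product of one-dimensional germs and of two-dimensional germs of type $I_2(m)$. So there are local coordinates such that each simple eigenvalue is one of the coordinates, while each double eigenvalue $\mu$ splits as
\begin{equation}\label{split}
r_\pm=w\pm\tau^{m/2},\qquad w(o)=\mu,\quad\tau(o)=0,
\end{equation}
where $w$ and $\tau$ are two further coordinates. We call the integer $m\geq2$ the \emph{index} of $\mu$. The case $m=2$ corresponds to two one-dimensional factors with the same eigenvalue, and $m\geq3$ to a point of the caustic.

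\subsection{Central invariants}

Let $r$ be a simple eigenvalue; then $f=g_1(dr,dr)\neq0$. For a given deformation the equation $\Delta=0$ has a formal root
\begin{equation}\label{ci}
\lambda=r+3cf\kappa^2+O(\kappa^3).
\end{equation}
The coefficient $c$ is the \emph{central invariant} of~\cite{dlz06}. It is locally a function of $r$ alone, as we will see again in Lemma~\ref{simple}.

Let $\Sigma\to M^\circ$ be the $n$-sheeted covering formed by the eigenvalues. A \emph{system of central invariants} is a holomorphic function $c$ on $\Sigma$ that is locally a function of the eigenvalue. Near an ordinary point the level sets of the eigenvalue on each local component of $\Sigma$ are non-empty and connected, as one sees in the coordinates above. Hence $c$ is given there by one germ $c(\lambda)\in\C\{\lambda-\mu\}$ for each simple eigenvalue $\mu$, and by two germs $c_\pm(\lambda)$ for each double one. The latter coincide if $m$ is odd.

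We call $c$ \emph{admissible} if~\eqref{adm} holds for all double eigenvalues at all ordinary points. Our aim is to show that admissible systems classify the deformations on an ordinary Frobenius manifold.

\section{Maurer-Cartan elements}\label{secmc}

In this Section we state the result of abstract deformation theory that we need. It was first applied to Hamiltonian operators by Getzler~\cite{g02}.

Consider differential graded Lie algebras of the form $\cL=\prod_{k\geq2}\cL_k$, with $d\cL_k\subset\cL_k$ and $[\cL_k,\cL_l]\subset\cL_{k+l}$. We call $k$ the \emph{order}. A Maurer-Cartan element is an element $Q$ of cohomological degree one such that $dQ+\frac12[Q,Q]=0$. The exponentials of the elements of degree zero act on such $Q$ by gauge transformations, and we denote the set of orbits by $\Def(\cL)$.

\begin{theorem}[\cite{gm88,g02,dr15}]\label{gm}
Let $\phi\colon\cL\to\cL'$ be the product of quasi-isomorphisms $\cL_k\to\cL'_k$, and suppose that it preserves the bracket. Then $\phi$ induces a bijection $\Def(\cL)\to\Def(\cL')$.
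\end{theorem}

\begin{remark}\label{twist}
If $Q$ is a Maurer-Cartan element, then $\phi$ is also a quasi-isomorphism for the differentials $d+[Q,\cdot]$ and $d+[\phi(Q),\cdot]$ on the parts of order $\geq k_0$, for any $k_0$. Indeed, the filtration by the order is complete, and the added terms act by zero on the associated graded complexes.
\end{remark}

Below, the cohomological degree of a $p$-vector is $p-1$. We keep writing $H^p$ for the cohomology in super degree $p$.

\section{Localization at the eigenvalues}\label{secloc}

In this Section we reduce the deformations of a pencil to local problems in $\lambda$, and treat these problems at ordinary points. The idea is to regard the polynomial complex of~\cite{b08,lz13} as the global sections of a complex of sheaves on the projective line. For finite-dimensional pencils the use of this line goes back to Gelfand and Zakharevich~\cite{gz91}.

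\subsection{The main proposition}

Consider an arbitrary pencil and a point $o\in M$. Let $\cL_k$ consist, in super degree $p$, of the elements $\eps^kQ(\lambda)$, where $Q$ is a polynomial of degree at most $p-1$ with coefficients in the stalk of $\hcF^p_{p+k-1}$ at $o$. In particular it is zero for $p=0$. With the differential $[P_\lambda,\cdot]$ we obtain an algebra $\cL$ as in Section~\ref{secmc}. Its Maurer-Cartan elements are linear in $\lambda$, and its gauge transformations do not depend on $\lambda$. So $\Def(\cL)$ is the set of equivalence classes of deformations of the pencil at $o$.

For $\mu\in\C$ we define $\cL(\mu)$ in the same way, for all $p\geq0$, but with arbitrary holomorphic germs at $(o,\mu)\in M\times\C$ as coefficients. It governs the deformations of the \emph{family} of Poisson structures $P_\lambda$ near $\lambda=\mu$, up to Miura transformations that depend on $\lambda$.

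\begin{proposition}\label{mainprop}
Let $\mu_1,\dots,\mu_l$ be the distinct eigenvalues at $o$. The natural map $\cL\to\bigoplus_j\cL(\mu_j)$ is a quasi-isomorphism in each order, and
\begin{equation}
\Def(\cL)\cong\prod_{j=1}^l\Def(\cL(\mu_j)).
\end{equation}
\end{proposition}

\begin{proof}
We first recall two facts from~\cite{g02,lz13}, now with coefficients that depend on $\lambda$. The kernel of $\partial$ on $\hcA$ consists of the functions of $\lambda$. The long exact sequence of the quotient $\hcF=\hcA/\partial\hcA$ therefore gives, for $d\geq1$, an exact sequence
\begin{equation}\label{les}
H^p_d(\hcA)\to H^p_d(\hcF)\to H^{p+1}_d(\hcA).
\end{equation}
Next, let the family be the direct sum of a family $P'$ and of the constant structure $\frac12\int\sum_y\theta_y\theta_y^1$ in some further variables $y$. The differential of the second summand is the de Rham differential in the variables $y^s$, with $dy^s=\theta_y^{s+1}$. The radial homotopy of the Poincar\'e lemma anticommutes with $D_{P'}$, hence
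\begin{equation}\label{poincare}
H(\hcA)=H(\hcA',D_{P'})\otimes\Lambda(\theta_y^0),
\end{equation}
where $\hcA'$ is the algebra of the first summand. A non-degenerate family is constant in suitable coordinates, holomorphic in $\lambda$. By~\eqref{les} and~\eqref{poincare} it has $H^p_d(\hcF)=0$ for all $d\geq1$.

Now let $\cO$ be the topological restriction of $\cO_{M\times\PP^1}$ to $\{o\}\times\PP^1$. Its stalk at $\mu$ is the ring of germs at $(o,\mu)$. By proper base change
\begin{equation}\label{basechange}
H^q(\PP^1,\cO(j))=\cO_{M,o}\otimes H^q(\PP^1,\cO_{\PP^1}(j)),
\end{equation}
which vanishes for $q>0$, $j\geq-1$. Form the sheaves $\hcA$ and $\hcF$ on $\PP^1$ with coefficients in $\cO$, fix $k\geq2$, and put
\begin{equation}
\cK^p=\hcF^p_{p+k-1}\otimes_{\cO_{\PP^1}}\cO_{\PP^1}(p-1),\qquad p\geq0.
\end{equation}
Since $P_\lambda$ is a global section of $\hcF^2_1(1)$, the operator $[P_\lambda,\cdot]$ makes $\cK$ a complex of sheaves. Its stalk at $\mu\in\C$ is $\cL(\mu)_k$.

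The sheaf $\cK^p$ is the cokernel of the map $\partial$ between two finite sums of copies of $\cO(p-1)$. This map is injective, except for $p=0$, $k=2$, when its kernel is $\cO_{\PP^1}(-1)$ and has no cohomology. By~\eqref{basechange}, the sheaves $\cK^p$ have no higher cohomology and $\Gamma(\PP^1,\cK)=\cL_k$.

At every point of $\PP^1$ other than $\mu_1,\dots,\mu_l$, including $\infty$, the family is non-degenerate. Since $p+k-1\geq1$, the stalk of $\cK$ is exact there. So the map from $\cK$ to the sum of the skyscraper complexes $\cK_{\mu_j}$ is a quasi-isomorphism. Both complexes are bounded below and consist of acyclic sheaves, hence the map on global sections is a quasi-isomorphism too. The second claim follows from Theorem~\ref{gm}.
\end{proof}

\subsection{Local models}

Let $W\subset O(n,\mathbb R)$ be a finite reflection group, possibly with non-zero fixed vectors, and let $v^i$ be orthonormal coordinates on $\C^n$. The constant structure $\frac12\int\sum_i\theta_i\theta_i^1$ descends to a polynomial Poisson structure $P^W$ on $\C^n/W$, see~\cite[Lecture 4]{d96}. We say that an eigenvalue $\mu$ at $o$ has \emph{type $W$} if a change of coordinates, holomorphic in $\lambda$, identifies the germ of $P_\lambda$ at $(o,\mu)$ with the germ of the constant family $P^W$ at $(0,\mu)$.

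The next lemma is a form of the known local description of the intersection form, cf.~\cite{d96,h02}.

\begin{lemma}\label{types}
At an ordinary point of a Frobenius manifold a simple eigenvalue has type $A_1$, and a double eigenvalue of index $m$ has the dihedral type $I_2(m)$.
\end{lemma}

\begin{proof}
Let $r$ be a simple eigenvalue, and let $y$ be coordinates centered at $o$ on the complementary factor. By~\eqref{cov},
\[
G_\lambda=\frac{\eta(\partial_r,\partial_r)}{r-\lambda}\,dr^2+G',
\]
where $G'$ is a holomorphic non-degenerate form in $dy$. Treating $\lambda$ as a parameter, we see that $G_\lambda$ becomes holomorphic and non-degenerate on the double cover $r-\lambda=z^2$.

For a double eigenvalue~\eqref{split} we again call the remaining coordinates $y$, and use the cover
\[
\tau=z_1z_2,\qquad w-\lambda=\tfrac12(z_1^m+z_2^m).
\]
It is the quotient by $W=I_2(m)$, branched along $(w-\lambda)^2=\tau^m$, which is the locus where $\lambda$ is an eigenvalue. Away from $z=0$ the branching is simple and so is the eigenvalue. By the first case the pull-back of $G_\lambda$ is holomorphic and non-degenerate there. The Hartogs theorem, applied to this metric and to its inverse, gives the same at $z=0$.

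In both cases we have a $W$-invariant flat metric, holomorphic in $\lambda$. Its flat coordinates that agree with $(z,y)$ to first order at $z=y=0$ are unique. So they are holomorphic in $\lambda$, and $W$ acts on them linearly. An equivariant linear change, holomorphic in $\lambda$, makes them orthonormal.
\end{proof}

\subsection{Simple eigenvalues}

For $W=A_1$ with mirror $v^1=0$ put $q=(v^1)^2/4$. Then $P^W$ is the direct sum of $\frac12\int q\theta\theta^1$ and of a constant structure.

\begin{lemma}\label{simple}
If $\mu$ has type $A_1$, then $H^1(\cL(\mu))=0$. Every deformation of the family is equivalent to exactly one in which the constant summand is unchanged and the other one is the Virasoro operator
\begin{equation}\label{vir}
q\partial+\tfrac12q^1+3c(\lambda)\eps^2\partial^3,\qquad c\in\C\{\lambda-\mu\}.
\end{equation}
For a deformation of the pencil of a Frobenius manifold, $c$ is the central invariant.
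\end{lemma}

\begin{proof}
The differential of $\frac12\int q\theta\theta^1$ is
\[
D=\sum_{s\geq0}\Big(\partial^s\big(q\theta^1+\tfrac12q^1\theta\big)\frac{\partial}{\partial q^s}+\partial^s\big(\tfrac12\theta\theta^1\big)\frac{\partial}{\partial\theta^s}\Big).
\]
We use the homotopy of~\cite{cps14}, which here applies to the whole complex:
\[
D\frac{\partial}{\partial\theta^1}+\frac{\partial}{\partial\theta^1}D=\sum_{s\geq0}\Big(\frac{s+2}2\,q^s\frac{\partial}{\partial q^s}+\frac{s-1}2\,\theta^s\frac{\partial}{\partial\theta^s}\Big).
\]
The right-hand side is diagonal on monomials, with eigenvalues in $\frac12\Z$, so it is invertible on convergent series without terms of eigenvalue zero. Its kernel is spanned by $1$, $\theta^1$, $\theta\theta^2$, $\theta\theta^1\theta^2$, and $D\theta^1=\frac12\theta\theta^2$. Thus the cohomology of $D$ is freely generated over $\C\{\lambda-\mu\}$ by $1$ and by the Gelfand-Fuks class $\theta\theta^1\theta^2$.

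By~\eqref{les} and~\eqref{poincare} we get $H^1_d(\hcF)=0$ for $d\geq1$ and $H^2_d(\hcF)=0$ for $d\geq4$. Moreover $D(\theta^1\theta^2)=\frac12\partial(\theta\theta^1\theta^2)$, so $H^2_3(\hcF)$ is freely generated by $\int\theta\theta^3=-\int\theta^1\theta^2$. Hence any deformation can be made equal to~\eqref{vir} modulo $\eps^3$, for a unique $c$. If the two agree modulo $\eps^k$, $k\geq3$, their difference in order $k$ is a cocycle, so it is removed by a Miura transformation of order $k$.

Finally, $\Delta$ is an invertible multiple of $q+3c(\lambda)\kappa^2$. Write $q=h\cdot(r-\lambda)$ with $h$ invertible. The identity $(g_2-\lambda g_1)(dq,dq)=q$ gives $h=1/f$ at $r=\lambda$, and we obtain~\eqref{ci}.
\end{proof}

Together with Proposition~\ref{mainprop} this recovers the semisimple classification of~\cite{dlz06,cps15}, in the form in which we need it.

\begin{corollary}\label{ss}
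At a point of $M^\circ$ the deformations are classified by $n$ arbitrary germs of central invariants, and no non-zero vector field of standard degree $\geq2$ preserves both $P_1$ and $P_2$.
\end{corollary}

\subsection{Double eigenvalues}

Consider a deformation of the constant family $P^W$, for any $W$. Let $\alpha$ be a linear form of unit length that defines a mirror. Near a generic point of the mirror the family has type $A_1$, so by Lemma~\ref{simple}
\begin{equation}\label{mirror}
\Delta=(\text{invertible})\cdot\big(\alpha^2+12c_\alpha(\lambda)\kappa^2\big).
\end{equation}
The generic part of the mirror is connected, hence $c_\alpha$ is a well-defined germ at $\mu$. It depends only on the equivalence class of the deformation and on the $W$-orbit of the mirror. For a double eigenvalue the orbits of mirrors correspond to the local components of $\Sigma$, and the $c_\alpha$ are the central invariants $c_\pm$.

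\begin{lemma}\label{exist}
Let $o$ be an ordinary point and let $c$ be an admissible system near $o$. Then there is a deformation at $o$ with central invariants $c$.
\end{lemma}

\begin{proof}
By Proposition~\ref{mainprop} and Lemma~\ref{types} it suffices to deform $P^W$ with the prescribed $c_\alpha(\lambda)$, for $W=A_1$ and $W=I_2(m)$. We leave the constant summand unchanged. For $A_1$ we take~\eqref{vir}, and for $I_2(2)=A_1\times A_1$ a direct sum of two such operators. For $m=5$ and $m\geq7$ we take the trivial deformation.

For $m=3,4,6$ we use the second Drinfeld-Sokolov bracket, that is, the classical $W$-algebra, of type $A_2$, $B_2$, $G_2$. By~\cite{dlz08} its dispersionless limit is $P^W$, and its central invariants are non-zero constants proportional to the squared lengths of the simple coroots. Their ratio is thus $1$, $2$, $3$, respectively. Only even powers of $\eps$ occur in this bracket. For $A_2$ this holds in the usual generators of $W_3$, and for $B_2$, $G_2$ it follows from homogeneity, since both generators have even weight.

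We may therefore replace $\eps^2$ by $h(\lambda)\eps^2$, for any germ $h$, and this multiplies both invariants by $h$. For even $m$ the rotation by $\pi/m$ preserves $P^W$ and exchanges the two invariants. In this way we obtain all pairs allowed by~\eqref{adm}.
\end{proof}

\section{A normal form}\label{secnf}

In this Section $M$ is an ordinary Frobenius manifold. We select a representative of each equivalence class by a rule that involves no division by functions on $M$. This will allow us to glue local deformations and to extend them in codimension two. The rule is modelled on the normal forms of scalar hierarchies in~\cite{lz06,dlyz16,br25}.

\subsection{Deformed flows}

In the semisimple case the following lemma is well known, cf.~\cite{lz13}.

\begin{lemma}\label{defflows}
Let $Y\in\hcF^1_1$ preserve $P_1$ and $P_2$. For every deformation, on an open set or at a point, there is a unique
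\[
Y^\eps=Y+\sum_{k\geq2}\eps^kY^{[k]},\qquad Y^{[k]}\in\hcF^1_{k+1},
\]
that preserves $P_1^\eps$ and $P_2^\eps$.
\end{lemma}

\begin{proof}
The lowest term of the difference of two solutions preserves $P_1$ and $P_2$. It vanishes on $M^\circ$ by Corollary~\ref{ss}, hence everywhere. By uniqueness and the Hartogs theorem it is enough to construct $Y^\eps$ at an ordinary point $o$.

We claim that near $(o,\mu)$, for each eigenvalue $\mu$, we have $Y=[P_\lambda,H]$ with $H\in\hcF^0_0$ holomorphic. In the coordinates $v$ of Lemma~\ref{types} the components of $Y$ are $\sum_jA_{ij}v^{j,1}$. Off the mirrors $Y$ preserves a constant non-degenerate structure, so $A$ is locally a Hessian matrix. Near a generic point of a mirror, say $v^1=0$, the endomorphism $A$ is holomorphic in the coordinates $(v^1)^2,v^2,\dots,v^n$. Thus only the entries $A_{1j}$, $j\neq1$, can have poles, and these equal $A_{j1}$. By the Hartogs theorem $A$ is holomorphic near $v=0$. It is therefore the Hessian of a function of $v$ and $\lambda$, which we make $W$-invariant by averaging. This proves the claim.

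Now $R=\eps[P^\eps_\lambda,Y]$ is an element of $\cL$ of order $\geq3$, closed for $[P^\eps_\lambda,\cdot]$. Its image in $\cL(\mu)$ equals
\[
-\big[P^\eps_\lambda,\ \eps[P^\eps_\lambda-P_\lambda,H]\big],
\]
the coboundary of an element of order $\geq3$. By Proposition~\ref{mainprop} and Remark~\ref{twist} we have $R=-[P_\lambda^\eps,X]$ for a vector field $X\in\cL$ of order $\geq3$. It does not depend on $\lambda$, and $Y^\eps=Y+\eps^{-1}X$ is the required solution.
\end{proof}

By uniqueness, $Y^\eps$ is linear in $Y$ and is compatible with Miura transformations.

\subsection{Normal deformations}

Apply Lemma~\ref{defflows} to the flows~\eqref{flows} and form the vector field
\begin{equation}
Z=Y_0^\eps-\sum_{a=1}^nt^aY_a^\eps,
\end{equation}
where $t^a$ multiplies the components. It is $O(\eps^2)$, and it is unchanged by affine changes of the flat coordinates. We call a deformation \emph{normal} if the components of $Z$ do not depend on the variable $\xi=t^{1,1}$. In arbitrary flat coordinates the condition reads $\sum_ae^a\,\partial Z/\partial t^{a,1}=0$, so it makes sense globally. It also follows that a direct sum of normal deformations is normal on the product manifold.

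\begin{lemma}\label{gauge}
Every deformation, on an open set or at a point, is brought to a normal one by a unique Miura transformation.
\end{lemma}

\begin{proof}
A Miura transformation with lowest term $\eps^kX$ leaves $Z$ unchanged modulo $\eps^k$. Up to a sign, it changes the coefficient of $\eps^k$ by $\sigma(X)=[Y_0,X]-\sum_at^a[Y_a,X]$, where the brackets are commutators of evolutionary vector fields. By the Leibniz rule,
\begin{equation}\label{sigma}
\sigma(X)^b=\sum_{a,c}\sum_{s\geq j\geq1}\binom sj\,t^{a,j}\,\partial^{s-j}(Y_a^c)\,\frac{\partial X^b}{\partial t^{c,s}}-\sum_aX^aY_a^b.
\end{equation}
Since $e$ is the unit and the structure constants do not depend on $t^1$, the expressions $Y^c_a-\delta^c_a\xi$ and $\partial^lY^c_a$, $l\geq1$, do not contain $\xi$. So in the first sum of~\eqref{sigma} only the terms with $j=s$, and those with $j=a=1$, contribute a new factor $\xi$. Collecting them we find
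\[
\sigma=\xi\,(\mathcal E-1)+\sigma'.
\]
Here $\sigma'$ does not raise the degree in $\xi$, and $\mathcal E$ multiplies a monomial by its weight, where functions on $M$ have weight $0$, $\xi$ has weight $1$, and every other $t^{c,s}$ with $s\geq1$ has weight $s+1$.

In standard degree $k\geq2$ the eigenvalues of $\mathcal E-1$ are positive integers. By descending induction on the degree in $\xi$, every element of $\hcF^1_{k+1}$ is in a unique way the sum of some $\sigma(X)$, $X\in\hcF^1_k$, and of a field that does not contain $\xi$. Existence and uniqueness in a chart follow by induction on $k$. By uniqueness the local transformations glue.
\end{proof}

\begin{proposition}\label{normal}
For every system of central invariants $c$ there is a unique normal deformation $P^\eps(c)$ on $M^\circ$ with these invariants. A deformation with invariants $c$ exists on $M$, resp.\ at a point $o$, if and only if all coefficients of $P^\eps(c)$ extend holomorphically to $M$, resp.\ to $o$. It is then equivalent to this extension.
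\end{proposition}

\begin{proof}
By Corollary~\ref{ss} and Lemma~\ref{gauge}, at each point of $M^\circ$ there is exactly one normal deformation with invariants $c$, and the same is true modulo each $\eps^N$. Hence these germs glue. Any deformation with invariants $c$ is equivalent to a normal one, which has to agree with $P^\eps(c)$ over $M^\circ$. Conversely, a holomorphic extension of $P^\eps(c)$ is a deformation by continuity.
\end{proof}

\section{The crystallographic restriction}\label{seccryst}

In this Section we prove that~\eqref{adm} is necessary. The localization and the normal form turn an arbitrary deformation into a homogeneous polynomial bracket on two fields, which we then study through its determinant $\Delta$.

A conclusion of this kind is familiar for $W$-algebras that are assumed to have primary generators and a non-degenerate vacuum~\cite{bw92}. Here neither property is given in advance. The primary fields and covariant operators in the proof are used as in~\cite{diz91}.

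\begin{proposition}\label{cryst}
Let $\mu$ be a double eigenvalue of index $m\geq3$ at an ordinary point $o$. The central invariants $c_\pm$ of any deformation modulo $\eps^{4m}$ near $o$ satisfy~\eqref{adm}.
\end{proposition}

\begin{proof}
It suffices to prove~\eqref{adm} for the numbers $c_\pm(\mu)$. Indeed, moving $o$ along $e$ we then get it for all $\lambda$ near $\mu$, and a holomorphic germ with values in a union of two lines takes values in one of them. We assume that the numbers $c_\pm(\mu)$ are not both zero.

Let $W=I_2(m)$ act on $\C^2$, and put $z_{1,2}=v^1\pm iv^2$. On $M_m=\C^2/W$ we use the coordinates
\[
T=\tfrac12z_1z_2,\qquad w=\tfrac12(z_1^m+z_2^m).
\]
We give $T$, $w$, $\partial$ the \emph{weights} $2$, $m$, $1$. The space $M_m$ is a Frobenius manifold with $P_2=P^W$ and $e=\partial/\partial w$, see~\cite{d96}.

\begin{lemma}\label{polyn}
There is a deformation $\Pi$ of $P^W$ on $M_m$, independent of $\lambda$, whose invariants $c_\alpha$ are the numbers $c_\pm(\mu)$, and whose entries $\Pi^{TT}$, $\Pi^{Tw}$, $\Pi^{ww}$ are polynomial and homogeneous of weights $3$, $m+1$, $2m-1$.
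\end{lemma}

\begin{proof}
By Lemma~\ref{types}, the given deformation yields a deformation of the constant family on $\C^n/W$. Evaluate it at $\lambda=\mu$ and regard the result as a deformation that does not depend on $\lambda$.

Let $M'$ be the product of $M_m$ and of $n-2$ one-dimensional Frobenius manifolds. Let $o'\in M'$ lie over the origin of $M_m$, with the other eigenvalues distinct and non-zero. The eigenvalue $0$ at $o'$ has type $W$. By Proposition~\ref{mainprop} there is a deformation modulo $\eps^{4m}$ of the pencil at $o'$, with constant central invariants $c_\pm(\mu),0,\dots,0$. So the corresponding normal deformation extends to $o'$ modulo $\eps^{4m}$. It is the direct sum of the normal deformations of the factors. Hence the normal deformation $(P_1^\eps,P_2^\eps)$ on $M_m^\circ$ with invariants $c_\pm(\mu)$ is holomorphic at the origin modulo $\eps^{4m}$.

Let $\phi$ be the map induced by $v\mapsto\zeta v$, $\zeta\in\C^*$. It is linear in the flat coordinates of $\eta$ and rescales $\circ$ and $e$ by constants. Therefore
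\[
\big(\zeta^{-m-2}\phi_*P_1^{\eps/\zeta},\ \zeta^{-2}\phi_*P_2^{\eps/\zeta}\big)
\]
is again a normal deformation of the same pencil. It has the same central invariants, because $r$ and $f$ in~\eqref{ci} have weights $m$ and $m-2$. By uniqueness it equals $(P_1^\eps,P_2^\eps)$. This says that the entries of $P_2^\eps$ are homogeneous of the stated weights.

For $k<4m$ the coefficient of $\eps^k$ in $P_2^\eps$ is homogeneous and holomorphic at the origin, hence polynomial. It contains $k+1$ derivatives, so it is zero for $2m-2<k<4m$. Let $\Pi$ be the sum of the terms with $k\leq2m-2$. Then $[\Pi,\Pi]$ has degree less than $4m$ in $\eps$ and vanishes modulo $\eps^{4m}$, so it is zero.
\end{proof}

The determinant $\Delta$ of $\Pi$ is a homogeneous polynomial of degree $2m$ in $v$ and $\kappa$. By~\eqref{mirror} and the uniqueness of Weierstrass division, it is divisible by $\alpha^2+12c_\alpha\kappa^2$ for each of the $m$ mirrors. These factors are coprime, so
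\begin{equation}\label{product}
\Delta=\text{const}\cdot\prod_\alpha\big(\alpha(v)^2+12c_\alpha\kappa^2\big),\qquad\text{const}\neq0.
\end{equation}
No $\alpha$ vanishes on a non-zero isotropic vector, and some $c_\alpha$ is non-zero. Consequently,
\begin{equation}\label{depends}
\text{the restriction of $\Delta$ to $T=0$ depends on $\kappa$.}
\end{equation}

\begin{lemma}\label{heights}
There is a point $\rho\in\C^2$ at which $\Delta$ is a non-zero multiple of
\[
(\kappa^2-1)\prod_{j=1}^{m-1}(\kappa^2-j^2).
\]
\end{lemma}

\begin{proof}
Set $\eps=1$ and write $\Pi$ as a Poisson vertex algebra bracket $\{\cdot_\kappa\cdot\}$ on the algebra $V$ of differential polynomials in $T$ and $w$. On the generators it is given by the entries of $\Pi$, with $\partial$ replaced by $\kappa$. Let $J$ be the differential ideal generated by $T$. By homogeneity there are constants $C$ and $b$ such that
\[
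\{T_\kappa T\}=(\partial+2\kappa)T+C\kappa^3,\qquad
\{T_\kappa w\}\equiv(\partial+m\kappa)w+b\kappa^{m+1}\pmod J.
\]
Define derivations $L_j$ of $V$ by
\[
\{T_\kappa\,\cdot\,\}=\sum_{j\geq-1}\frac{\kappa^{j+1}}{(j+1)!}L_j.
\]
The derivation $L_j$ lowers the weight by $j$. The Jacobi identity gives $[L_i,L_j]=(i-j)L_{i+j}$, and sesquilinearity gives $[L_j,\partial]=(j+1)L_{j-1}$. In particular $L_{-1}-\partial$ commutes with all $L_j$.

Suppose that $C=0$. Then all $L_j$ preserve $J$. The elements $L_1w$ and $L_{m-1}w$ lie in $J$, as their weights are between $1$ and $m-1$. So $(2-m)L_mw=[L_1,L_{m-1}]w$ lies in $J$, which means $b=0$. Then $\Delta=-m^2w^2$ at $T=0$, contrary to~\eqref{depends}. Hence $C\neq0$.

Next we make the second generator primary. Let $V_0$ be the common kernel of the $L_j$ with $j\geq2$. We have $L_{s+2}\partial^sT=(s+3)!\,C$ and $L_j\partial^sT=0$ for $j>s+2$. By this triangularity, the unipotent group generated by $L_2,\dots,L_N$ on the variables of weight $\leq N$ acts simply transitively on the values of $T,\partial T,\dots,\partial^{N-2}T$. It follows that $V_0\to V/J$ is an isomorphism. Let $\tw\in V_0$ be the element congruent to $w$; it has weight $m$.

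The operators $L_1$, $L_0-m$ and $L_{-1}-\partial$ preserve $V_0$ and send $\tw$ to $J$. So they annihilate $\tw$, and
\begin{equation}\label{primary}
\{T_\kappa\tw\}=(\partial+m\kappa)\tw.
\end{equation}
Since $\tw-w$ is a differential polynomial in $T$, replacing $w$ by $\tw$ does not change $\Delta$.

The flows of the functionals $\int\chi(x)T\,dx$ preserve the bracket. They act as infinitesimal changes of the loop variable $x$, under which $\tw$ is a density of weight $m$ and $T/C$ is a projective connection. Therefore the operator $B=\Pi^{\tw\tw}|_{\tw=0}$, from densities of weight $1-m$ to densities of weight $m$, depends covariantly on $T$. For $T=0$ it equals $\beta\partial^{2m-1}$ with a constant $\beta$. Locally any $T$ is $C$ times the Schwarzian derivative of a function $y(x)$, and then
\begin{equation}\label{bol}
B=\beta\,(y')^m\circ\partial_y^{2m-1}\circ(y')^{m-1}.
\end{equation}

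Suppose that $\beta=0$, so that $B=0$. By homogeneity, $\{\tw_\kappa\tw\}$ is then the sum of $\varphi(\kappa,\partial)\tw$, with $\varphi$ homogeneous of degree $m-1$, and of terms that contain both $\tw$ and $T$. The brackets of $\tw$ with the generators have no constant terms. Hence the linear part of the Jacobi identity says that $\varphi$ defines a Lie conformal algebra on $\C[\partial]\tw$. For such an algebra $\varphi$ is a constant multiple of $\partial+2\kappa$, see~\cite{dk98}. As $m\geq3$, we get $\varphi=0$. Again $\Delta=-m^2w^2$ at $T=0$, contrary to~\eqref{depends}. Hence $\beta\neq0$.

Finally take $y=e^x$, which gives the constant $T=-C/2$, and let $\rho$ lie over the constant loop $T=-C/2$, $\tw=0$. By~\eqref{primary} and~\eqref{bol} the matrix $\Pi$ is diagonal there, with entries $C\partial(\partial^2-1)$ and $\beta\prod_{|j|<m}(\partial-j)$. This proves the Lemma.
\end{proof}

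We now compare Lemma~\ref{heights} with~\eqref{product}. The degree in $\kappa$ shows that all $c_\alpha$ are non-zero. Let $\alpha_j$, $j\in\Z/2m$, be the unit forms of the mirrors in cyclic order, with invariants $c_j$. These depend only on the parity of $j$. Choose square roots $\gamma_j$ of $-12c_j$ that also depend only on the parity, and put $n_j=\alpha_j(\rho)/\gamma_j$. Then the $n_j$ are integers, and $|n_0|,\dots,|n_{m-1}|$ are, in some order,
\begin{equation}\label{list}
1,\ 1,\ 2,\ \dots,\ m-1.
\end{equation}
The linear relation between $\alpha_{j-2}$, $\alpha_j$, $\alpha_{j+2}$ gives
\begin{equation}\label{rec}
n_{j-2}+n_{j+2}=2\cos(2\pi/m)\,n_j.
\end{equation}
So the algebraic integer $2\cos(2\pi/m)$ is rational, and $m\in\{3,4,6\}$. For $m=3$ there is nothing more to prove.

For $m=4,6$ the sums of $\alpha_j^2$ over even and over odd $j$ are the same quadratic form. Hence
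\[
\frac{c_0}{c_1}=\frac{n_1^2+n_3^2+\dots+n_{m-1}^2}{n_0^2+n_2^2+\dots+n_{m-2}^2}.
\]
For $m=4$, by~\eqref{list}, this ratio or its inverse is $10/5$ or $13/2$. From $\alpha_{-1}+\alpha_1=\sqrt2\,\alpha_0$ we see that $2c_0/c_1$ is the square of the rational number $(n_{-1}+n_1)/n_0$. This excludes the second value.

For $m=6$, by~\eqref{rec}, in each parity class one of the three absolute values is the sum of the other two. The only such partition of~\eqref{list} is $\{1,4,5\}$, $\{1,2,3\}$. So the ratio or its inverse is $42/14=3$. The Proposition follows.
\end{proof}

\section{Classification of the deformations}\label{secmain}

In this Section we combine the previous results and apply them to the two main families of Frobenius manifolds with a caustic.

\subsection{The main theorem}

\begin{theorem}\label{mainthm}
Let $M$ be a generically semisimple Frobenius manifold such that $E\circ$ has an eigenvalue of multiplicity $\geq3$ only on a set of codimension $\geq2$. Then the central invariants define a bijection between the equivalence classes of holomorphic deformations of the pencil on $M$ and the admissible systems of central invariants. Each class contains exactly one normal deformation.

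The same holds for the deformations at an arbitrary point $o\in M$ and the germs at $o$ of admissible systems.
\end{theorem}

\begin{proof}
The central invariants of a deformation on $M$ are admissible by Proposition~\ref{cryst}. By Proposition~\ref{normal} they determine its class and its normal representative.

Let $c$ be admissible. By Lemma~\ref{exist} and Proposition~\ref{normal}, each coefficient of $P^\eps(c)$ extends from $M^\circ$ to every ordinary point. By the Hartogs theorem it extends to $M$, and we obtain a deformation on $M$ with invariants $c$.

For the last claim it remains to see that the invariants of a deformation at $o$ are admissible on some neighbourhood. The indices near $o$ are bounded by the order $m_0$ to which the discriminant of the characteristic polynomial of $E\circ$ vanishes at $o$. So we can apply Proposition~\ref{cryst} on a neighbourhood where the deformation is defined modulo $\eps^{4m_0}$.
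\end{proof}

\begin{remark}
The assumption on the codimension is a real restriction. It fails along $t^2=0$ for the three-dimensional Frobenius manifold given by the Chazy equation~\cite[Appendix C]{d96}. In such a case Theorem~\ref{mainthm} applies to the complement of the divisors of triple collisions, and we make no claim about the extension across them.
\end{remark}

\subsection{Consequences}

The pencil of the Dubrovin-Zhang hierarchy has all central invariants equal to $1/24$, see~\cite{lwz21}. By Theorem~\ref{mainthm}, a deformation with these invariants exists on an ordinary Frobenius manifold if and only if no index exceeds $3$.

\begin{theorem}
Let $M$ be the base of a miniversal unfolding of an isolated hypersurface singularity, with any of its Frobenius structures given by a primitive form. The equivalence classes of deformations at the origin are in bijection with the germs $c\in\C\{\lambda\}$. In the class of $c$, all central invariants are equal to $c$.
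\end{theorem}

\begin{proof}
The eigenvalues are the critical values. Outside a set of codimension two, the only degenerations are a critical point of type $A_2$ and two Morse points with the same value, cf.~\cite[Chapter 5]{h02}. So $M$ is ordinary with indices $2$ and $3$, and every system of central invariants is admissible.

The covering $\Sigma$ is the complement of a proper analytic subset in the critical set of the unfolding. The critical set is a smooth germ, the critical value is a submersion on it, and the removed subset is invariant under the addition of constants. Hence, for a suitable representative, the level sets of the critical value in $\Sigma$ are non-empty and connected. A germ of a system is therefore a single function of $\lambda$.
\end{proof}

\begin{theorem}\label{coxeter}
Let $W$ be an irreducible finite Coxeter group of rank $n$, and let $M=\C^n/W$ carry its polynomial Frobenius structure. The equivalence classes of deformations on $M$ are as follows.
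\begin{enumerate}
\item For the types $A$, $D$, $E$ they are parametrized by one entire function.
\item For $B_n$ and $F_4$, resp.\ $G_2$, they are parametrized by the ordered pairs of entire functions one of which is twice, resp.\ three times, the other.
\item For $H_3$, $H_4$ and $I_2(m)$ with $m=5$ or $m\geq7$, every deformation is trivial.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $P_2=P^W$, and $\lambda$ is an eigenvalue at $o$ exactly when $o-\lambda e$ lies on the discriminant of $W$. So $\Sigma$ is the product of $\C$ and of a dense Zariski open subset of the discriminant. A system of central invariants thus consists of one entire function for each orbit of mirrors.

The eigenvalues $r$ have locally bounded differentials, since $dr(X)$ is an eigenvalue of $X\circ$. Hence the multiplicity of an eigenvalue is at most the multiplicity of the discriminant at the corresponding point. Where the stabilizer has rank one, the discriminant is smooth and the eigenvalue is simple. Where the stabilizer is $I_2(m)$, the discriminant is locally $w^2=\tau^m$, so the eigenvalue is double of index $m$. Stabilizers of higher rank give a set of codimension two in $M$, so $M$ is ordinary.

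Every stabilizer of rank two is conjugate to one generated by two simple reflections. Admissibility is therefore the condition~\eqref{adm} for each edge of the Coxeter graph, with $m$ the label of the edge. The graph is connected, and the three cases follow.
\end{proof}

We conclude with a counterpart of the Darboux theorem of~\cite{g02} for the degenerate brackets $P^W$. It extends the local classification to pencils that need not come from a Frobenius manifold.

\begin{theorem}
Let $W$ be any finite reflection group. The deformations of the constant family $P^W$ at $(0,\mu)$ are classified by the germs $c_\alpha(\lambda)$, one for each orbit of mirrors, subject only to~\eqref{adm} for each edge of the Coxeter graph.

If the eigenvalues of an arbitrary pencil at $o$ have types $W_1,\dots,W_l$, then its deformations at $o$ are classified by an independent choice of such data for each $W_j$.
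\end{theorem}

\begin{proof}
We may take $\mu=0$. Let $M'$ be the product of the orbit spaces of the irreducible factors of $W$ and of $\dim(\C^n)^W$ one-dimensional Frobenius manifolds. It is ordinary, since the eigenvalues of different factors can be shifted independently. Let $o'$ lie over the origins of the orbit spaces, with the other eigenvalues distinct and non-zero. Then the eigenvalue $0$ has type $W$.

By Theorem~\ref{mainthm} and the proof of Theorem~\ref{coxeter}, the deformations at $o'$ are classified by the stated data together with one arbitrary germ for each non-zero eigenvalue. By Proposition~\ref{mainprop} this bijection is the product of the maps that assign to each local deformation its invariants. So each of these maps is a bijection, which gives the first claim. The second follows from the first and Proposition~\ref{mainprop}.
\end{proof}

\end{document}
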